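\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cnj}[pro]{Conjecture}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfns}[pro]{Definitions}
\newtheorem{rmkk}[pro]{Remark}
\newtheorem{rmkks}[pro]{Remarks}

\newcommand{\s}{\Sigma}
\newcommand{\din}{\partial_{\mathrm{in}}}
\newcommand{\dout}{\partial_{\mathrm{out}}}
\newcommand{\ff}{\mathbb{F}_3}
\newcommand{\wt}{\widetilde}

\title[Double covers with smaller Heegaard genus]
{Hyperbolic 3-manifolds whose double covers have much smaller Heegaard genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed orientable hyperbolic 3-manifolds $M_k$ and unbranched
double covers $\wt M_k \to M_k$ so that $g(M_k) \geq 5k^3 - 8k^2$ and
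$g(\wt M_k) \leq 4k^3 + O(k^2)$. (Here $g(\cdot)$ denotes Heegaard genus.)
Thus the Heegaard genus of a hyperbolic manifold can drop in a finite cover by
an arbitrarily large amount, and even by a definite factor.
\end{abstract}
\maketitle

\section{Introduction and statements of results}
\label{intro}

Let $M$ be a closed orientable 3-manifold and let $\wt M \to M$ be a connected
cover of degree $d$. We write $g(\cdot)$ for Heegaard genus. A Heegaard surface
for $M$ lifts to one for $\wt M$, and so:
\begin{equation}
\label{eq:lift}
g(\wt M) \leq d\,(g(M)-1) + 1.
\end{equation}
This inequality can be far from sharp, since all the cyclic covers of a surface
bundle that are dual to the fiber have bounded genus. It is much harder to find
a hyperbolic manifold that has \emph{larger} genus than one of its covers.
Reid found an example with $g(\wt M) = g(M) - 1$; see
\cite[Section~4]{shalen}. In the same paper Shalen conjectured that the rank of
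the fundamental group of a hyperbolic manifold drops by at most one in a finite
cover, and also that this rank equals the Heegaard genus. Together these
statements predict that Reid's example is extremal:

\begin{cnj}[the genus form of Shalen's Conjecture]
\label{cnj:shalen}
If $\wt M$ is a finite cover of a closed orientable hyperbolic 3-manifold $M$,
then $g(\wt M) \geq g(M) - 1$.
\end{cnj}

Rieck and Rubinstein \cite{rr} gave a bound in this direction for double
covers: if $\wt M$ is irreducible, atoroidal and has a strongly irreducible
Heegaard surface of genus $g$, then $g(M) \leq 4g-3$. Li \cite{li-rank} later
showed that rank and genus can differ by an arbitrarily large amount. This
removes one of the two reasons for believing Conjecture~\ref{cnj:shalen}, but
it does not decide the conjecture. We know of no earlier hyperbolic example in
which the genus drops by more than one. We prove:

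\begin{thm}
\label{thm:main}
There is a constant $C$ with the following property. For every integer
$k \geq 5$ there are a closed orientable hyperbolic 3-manifold $M_k$ and a
connected unbranched double cover $\wt M_k \to M_k$ so that:
\begin{enumerate}
\item $g(M_k) \geq 5k^3 - 8k^2$.
\item $g(\wt M_k) \leq 4k^3 + Ck^2$.
\end{enumerate}
\end{thm}

\begin{rmkks}
\begin{enumerate}
\item The manifolds $M_k$ are Haken, and so are their covers.
\item For any double cover, the rank of $\pi_1(M)$ is at most $g(\wt M)+1$.
  Hence a double cover that violates Conjecture~\ref{cnj:shalen} must have a
  base whose rank is smaller than its genus. Theorem~\ref{thm:main} says
  nothing about the rank form of Shalen's Conjecture.
\item We do not claim that the ratio $4/5$ is optimal, and we do not know if
  $g(\wt M)/g(M)$ is bounded away from zero.
\end{enumerate}
\end{rmkks}

Conjecture~\ref{cnj:shalen} is therefore false, and it cannot be repaired by
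replacing $1$ with another constant:

\begin{cor}
\label{cor:drop}
Given an integer $n$ and $\epsilon > 0$, there are a closed orientable
hyperbolic 3-manifold $M$ and a double cover $\wt M \to M$ so that
$$g(\wt M) \leq g(M) - n \qquad \text{and} \qquad
g(\wt M) \leq (4/5 + \epsilon)\, g(M).$$
\end{cor}

\begin{proof}
Take $M = M_k$ with $k$ large.
\end{proof}

The theorem also shows that making a Heegaard splitting symmetric can more than
double its genus:

\begin{cor}
\label{cor:invariant}
Given $\epsilon>0$, there is a free involution of a closed orientable
hyperbolic 3-manifold $\wt M$ so that any Heegaard splitting of $\wt M$ into
two invariant handlebodies has genus at least $(5/2 - \epsilon)\, g(\wt M)$.
\end{cor}

\begin{proof}
Take the covering involution of $\wt M_k$ with $k$ large. The quotient of a
handlebody by a free orientation preserving involution is a handlebody. Hence
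such a splitting is lifted from $M_k$, and has genus at least $2g(M_k)-1$.
\end{proof}

Our starting point is the study of tunnel number under connected sum. In their
work on Morimoto's Conjecture, Kobayashi and Rieck \cite[Proposition~2.2]{kr}
considered a knot exterior glued to the product of a planar surface and a
circle. They showed that, in the absence of suitable essential surfaces, a
strongly irreducible Heegaard surface consists of a bridge surface for the knot
together with vertical annuli in the product. Bridges on one side of such a
product can thus take the place of handles on the other side. This exchange is
responsible for the degeneration of tunnel number found by Morimoto
\cite{morimoto} and by Li and Qiu \cite{lq}; see also \cite{schsch}.

We add two observations. First, a surface bundle with boundary supplies bridges
at a price that does not go up in a cyclic cover. Second, the vertical annuli
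lie over \emph{disjoint} arcs in a planar surface. We arrange that the arcs
needed in $M$ would have to cross, while those needed in $\wt M$ can all be
drawn. The handles that cannot be saved in $M$ account for the difference
between $5k^3$ and $4k^3$.

Two features of the construction come from earlier work. Books of $I$-bundles
glued to pieces of high distance appear in \cite{lq}. Complicated gluings are
used to control the way a Heegaard surface passes through a network of pieces
in \cite{bachman} and \cite{bds}.

\medskip

\noindent{\bf Outline.} In Section~\ref{sec:construction} we state the results
that we quote, and construct a manifold $N$, a chain $W$ of copies of $N$, and
the hyperbolic manifold $M = M_k$. Section~\ref{sec:decomposing} contains two
propositions about $N$: Proposition~\ref{pro:normal} describes its
incompressible surfaces, and Proposition~\ref{pro:handles} counts the handles
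needed between them. In Section~\ref{sec:lower} we bound $g(W)$ from below. In
Section~\ref{sec:upper} we construct $\wt M$ and bound its genus from above.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\begin{rmkk}
The reader who wants to see the mechanism first may compare the Claim in the
proof of Proposition~\ref{pro:lower}, where arcs are forced to cross, with the
Claim in the proof of Proposition~\ref{pro:upper}, where they are not.
\end{rmkk}

\section{Constructing $M$.}
\label{sec:construction}

From now on $k \geq 5$ is fixed and $G = 5k^3$. The constants implied by
$O(\cdot)$ are absolute. All 3-manifolds are compact and orientable, and
gluing maps are chosen to keep them so. The surfaces we cut along are
two-sided.

\begin{dfns}
\label{dfn:ghs}
\begin{enumerate}
\item A \emph{generalized Heegaard splitting} of a 3-manifold $U$ has a
  collection of disjoint, closed, transversely oriented surfaces, called
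  \emph{thin levels}, that includes $\partial U$. They cut $U$ into
  \emph{blocks}. For a block $R$, we write $\din R$ and $\dout R$ for the parts
  of $\partial R$ where the orientation points into and out of $R$. Each block
  has a Heegaard surface $S_R$ separating $\din R$ from $\dout R$. The directed
  graph dual to the thin levels is required to have no directed cycle, so the
  blocks are partially ordered.
\item For a block $R$ we set
  $$h(R) = \tfrac12\big(\chi(\din R) - \chi(S_R)\big), \qquad
    h^*(R) = \tfrac12\big(\chi(\dout R) - \chi(S_R)\big).$$
  Thus $h(R)$ is the number of 1-handles minus the number of 0-handles when $R$
  is built from $\din R$ using $S_R$. Reversing all the transverse orientations
  exchanges $h$ and $h^*$. We extend $h$ and $h^*$ additively to unions of
  blocks.
\item The \emph{genus} of the splitting is the genus $g$ of its amalgamation.
  It is at least the genus of each $S_R$, and it satisfies:
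  \begin{equation}
  \label{eq:genus}
  h(U) + h^*(U) = 2g - 2 + \tfrac12 \chi(\partial U).
  \end{equation}
\item The splitting is \emph{strongly irreducible} if every $S_R$ is strongly
  irreducible in $R$. This includes the requirement that $S_R$ has genus at
  least two and compresses to both sides, so that $h(R), h^*(R) \geq 1$.
\end{enumerate}
\end{dfns}

By Scharlemann and Thompson \cite{schthom}, an irreducible manifold $U$ with
incompressible boundary and $g(U) \geq 2$, other than a product, has a strongly
irreducible generalized Heegaard splitting of genus at most $g(U)$. The thin
levels of a strongly irreducible splitting are incompressible. We need two
further facts. The first concerns the distance $d(S)$ of a Heegaard surface
\cite{hempel}.

\begin{pro}
\label{pro:distance}
Let $S$ be a Heegaard surface for $Y$ that compresses to both sides.
\begin{enumerate}
\item If $d(S) \geq 3$, then $Y$ contains no essential sphere, disk, annulus or
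  torus. If $d(S) > 2G$, then every closed connected incompressible surface in
  $Y$ of genus at most $G$ is boundary parallel.
\item If $d(S) > 2G$, then every strongly irreducible Heegaard surface for $Y$
  of genus at most $G$ is isotopic to $S$.
\item Given two closed surfaces without sphere components (possibly empty or
  disconnected), and an integer $p \geq 2$ larger than the total genus of each,
  there are pairs $(Y,S)$ with $g(S)=p$ and $d(S)$ arbitrarily large, so that
  the parts of $\partial Y$ on the two sides of $S$ are the given surfaces.
\end{enumerate}
\end{pro}

\begin{proof}
For (1) see \cite{hempel}, \cite{hartshorn} and
\cite[Theorem~3.1]{scharlemann}. By \cite{schtom}, a Heegaard surface of genus
at most $G$ is obtained from $S$ by stabilizations and boundary stabilizations.
Either operation yields a weakly reducible surface, and (2) follows. For (3),
take a genus $p$ splitting of large distance of a closed manifold
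\cite{hempel}, and remove neighborhoods of suitable disjoint subgraphs of the
two spines. This creates no new compressing disks, so the distance does not
decrease.
\end{proof}

\begin{pro}
\label{pro:barrier}
Take finitely many irreducible 3-manifolds with incompressible boundary, none
of them an $I$-bundle. Pair off some of their boundary components, the two
members of each pair having the same genus, at least two. The gluing maps can
be chosen so that, in the resulting manifold, every gluing surface is isotopic
to a thin level of every strongly irreducible generalized Heegaard splitting of
genus at most $G$.
\end{pro}

\begin{proof}
This is the barrier theorem of Bachman
\cite[Section~5 and Lemma~8.9]{bachman}, applied to one gluing after another.
It builds on the work of Lackenby \cite{lackenby} and Li \cite{li-amalgam}.
\end{proof}

\medskip
\noindent{\bf The bundle $X$.} Let $F$ be a torus with $4k$ holes, so that
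$\chi(F) = -4k$.

\begin{lem}
\label{lem:bundle}
There is a homeomorphism $\varphi$ of $F$, with mapping torus $X$, so that:
\begin{enumerate}
\item $\varphi$ permutes the components of $\partial F$ cyclically. Hence
  $T = \partial X$ is a single torus.
\item The stable translation length of $\varphi$ on the curve complex of $F$ is
  greater than $4G^2$. In particular $X$ is hyperbolic.
\item There is a homomorphism $\rho : \pi_1(X) \to \{\pm 1\}$, equal to $-1$ on
  the components of $\partial F$, for which the twisted homology
  $H_1(X;\ff^\rho)$ has dimension $4k$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\rho_0 : \pi_1(F) \to \{\pm1\}$ equal to $-1$ on every boundary
component. Then $H_1(F;\ff^{\rho_0})$ has dimension $4k$. It is the
$(-1)$-eigenspace in $H_1(\widehat F;\ff)$, where $\widehat F$ is the
corresponding closed branched double cover. A half twist exchanging two holes
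lifts to a Dehn twist of $\widehat F$, and the cube of a Dehn twist acts
trivially on $H_1(\widehat F;\ff)$. A product $\varphi_0$ of $4k-1$ such cubes
can be chosen to permute the holes cyclically.

Let $\Gamma$ be the group of mapping classes that preserve each hole, preserve
$\rho_0$, and have a lift acting trivially on $H_1(\widehat F;\ff)$. It has
finite index, so it contains a pseudo-Anosov $\psi$. By \cite{mm} the curve
complex is hyperbolic and $\psi$ acts loxodromically, say with attracting and
repelling points $\lambda_+$ and $\lambda_-$. After composing $\varphi_0$ with
an element of $\Gamma$ we may assume that $\varphi_0(\lambda_+) \neq
\lambda_-$. Then the stable translation length of $\varphi_0\psi^n$ tends to
infinity. Let $\varphi = \varphi_0\psi^n$ with $n$ large. It is pseudo-Anosov,
so $X$ is hyperbolic \cite{thurston}. The lift of $\varphi$ that acts trivially
determines an extension $\rho$ of $\rho_0$, and the Wang sequence gives~(3).
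\end{proof}

\medskip
\noindent{\bf The manifold $N$.} Let $P$ be an oriented disk. We divide
$\partial P$ into intervals that are alternately called \emph{walls} and
\emph{doors}. A \emph{socket} is an interval made of $2k+1$ consecutive walls
and the $2k$ doors between them. Its first, third, \dots, last walls are
\emph{low} and the remaining $k$ walls are \emph{high}. Going around
$\partial P$ we meet, in this order,
\begin{equation}
\label{eq:order}
\omega_1,\ q_{1,1},\ q_{1,2},\ \dots,\ q_{1,k},\
\omega_2,\ q_{2,1},\ q_{2,2},\ \dots,\ q_{2,k}.
\end{equation}
Here $\omega_1$ and $\omega_2$ are single walls and the $q_{j,i}$ are sockets.
Consecutive terms, including the last and the first, are separated by a single
door, called a \emph{gap}. We say that $q_{j,i}$ has \emph{row} $j$ and
\emph{level} $i$.

Remove from the interior of $P$ the interiors of $k-1$ disjoint disks
$D_2,\dots,D_k$, called \emph{holes}, and denote the result by $P^\circ$.
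Choose disjoint arcs $\tau_t \subset P^\circ$, called \emph{tethers}, joining
$\partial D_t$ to $\omega_1$ when $t$ is odd and to $\omega_2$ when $t$ is
even. We require that along each of $\omega_1$ and $\omega_2$ the tethers
arrive in \emph{decreasing} order of $t$.

The manifold $N$ is obtained from $P^\circ \times S^1$ by attaching the
following pieces.
\begin{enumerate}
\item For each socket, a \emph{large page} $Q \times I$, where $Q$ has genus
  $5k^2$ and $2k$ boundary components. We glue $\partial Q \times I$ to
  $(\text{the doors of the socket}) \times S^1$, with $Q \times \{0\}$ next to
  the low walls and $Q \times \{1\}$ next to the high walls.
\item For each of the $2k+2$ gaps, a \emph{small page} $Q \times I$, where $Q$
  is a torus with one hole. We glue $\partial Q \times I$ to
  $(\text{the gap}) \times S^1$.
\item For each hole $D_t$, a copy $X_t$ of $X$. We glue its boundary $T_t$ to
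  $\partial D_t \times S^1$ so that the fibers of $X_t$ meet $T_t$ in circles
  of the form $\{\text{point}\} \times S^1$.
\end{enumerate}
For each socket, $\partial N$ has a \emph{low surface} of genus $5k^2+k+1$
containing the low walls, and a \emph{high surface} of genus $5k^2+k$
containing the high walls. There are two more components $\Omega_1$ and
$\Omega_2$, of genus two, containing $\omega_1$ and $\omega_2$.

The manifold $N$ is toroidal, and we correct this by drilling. The endpoint of
$\tau_t$ on $\partial D_t$ determines a boundary circle of a fiber of $X_t$.
Let $\alpha_t$ be an essential arc in that fiber with both ends on that circle.
Extend it by $\tau_t \times \{\text{two points}\}$ to an arc $\widehat\alpha_t$
with both ends on $\Omega_1$ or on $\Omega_2$. Let $N'$ be the exterior of the
arcs $\widehat\alpha_t$ in $N$. The surfaces $\Omega_j$ are replaced by
surfaces $\Omega_j'$ of genus at most $k+2$.

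\begin{lem}
\label{lem:atoroidal}
$N$ and $N'$ are irreducible and have incompressible boundary, and $N'$
contains no incompressible torus.
\end{lem}

\begin{proof}
Let $X'$ be the exterior of $\alpha = \alpha_t$ in $X = X_t$. It is clearly
irreducible. Lifting to the infinite cyclic cover $F \times \mathbb{R}$ shows
that $\alpha$ is not homotopic into $T$.

Suppose that $X'$ contains an incompressible torus. It is not parallel to $T$
in $X$, for then $\alpha$ would lie in a collar of $T$. So it compresses in
$X$. It does not bound a solid torus in $X$, as this solid torus would miss
$\alpha$. Hence it lies in a ball, and lifts to the infinite cyclic cover of
$X'$. That cover is $F \times \mathbb{R}$ with a level arc removed at each
integer height. It is an increasing union of handlebodies, since passing an arc
amounts to attaching a 1-handle. This is a contradiction.

If the genus two surface $\partial X'$ were compressible, then $X'$, being
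irreducible and free of incompressible tori, would be a handlebody. Then
$\pi_1(X)$ would have two generators, contrary to Lemma~\ref{lem:bundle}(3). So
$\partial X'$ is incompressible.

Next, for each $t$ take an arc in $P^\circ$ that cuts off a small neighborhood
of $\partial D_t \cup \tau_t$, and let $A_t$ be the vertical annulus over it.
Consider the $A_t$ together with the annuli $(\text{door}) \times S^1$. These
annuli cut $N'$ into a solid torus, the pages, and copies of $X'$. They are
incompressible on both sides, so $N'$ is irreducible.

Suppose that a compressing disk for $\partial N'$ meets the annuli minimally.
It cannot miss them, because in each piece the part of the boundary outside the
annuli is incompressible. So an outermost subdisk lies in one piece and meets
the annuli in a single spanning arc. This is impossible in the solid torus,
where there are several parallel annuli. It is impossible in a page, where the
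boundary of the subdisk would pass from one face to the other exactly once. And
it is impossible in $X'$, whose boundary is incompressible. Hence $\partial N'$
is incompressible. The same arguments, with $X$ in place of $X'$, apply to $N$.

Finally, suppose that an incompressible torus in $N'$ meets the annuli
minimally. It does not lie in a single piece. So it meets a page or a copy of
$X'$ in an incompressible annulus that is not parallel into the cutting annuli.
A page contains no such annulus. An incompressible annulus in $X'$ with
boundary in $A_t$ is boundary parallel in the hyperbolic manifold $X$. The
parallelism misses $\alpha$, as $\alpha$ is not homotopic into $T$. Since
$\partial\alpha$ lies in $T \setminus A_t$, the annulus is parallel into $A_t$
within $X'$. This is again a contradiction.
\end{proof}

\medskip
\noindent{\bf The manifolds $W$ and $M$.} Use
Proposition~\ref{pro:distance}(3) to choose manifolds $Y_0,\dots,Y_{k^2}$, each
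with a Heegaard surface of genus $2(5k^2+k+1)+1$ and distance greater than
$2G$. The part of $\partial Y_\ell$ on one side of this surface, the
\emph{bottom}, consists of two surfaces of genus $5k^2+k$. The part on the
other side, the \emph{top}, consists of two surfaces of genus $5k^2+k+1$. The
exceptions are that $Y_0$ has empty bottom and $Y_{k^2}$ has empty top.

Take $k$ copies $N_1,\dots,N_k$ of $N$. For the two sockets of level $i$ in
$N_s$, put $\ell = (s-1)k+i$. Glue their low surfaces to the top of
$Y_{\ell-1}$ and their high surfaces to the bottom of $Y_\ell$. We choose the
gluing maps by Proposition~\ref{pro:barrier}, and call the result $W$. It is
connected, and its boundary consists of the copies of $\Omega_1$ and
$\Omega_2$.

Let $W' \subset W$ be obtained by replacing each $N_s$ with $N_s'$. It is
irreducible and has incompressible boundary. For each component of
$\partial W'$ choose a \emph{cap}, that is, a manifold bounded by that surface
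and having a Heegaard surface of genus $k+3$ and distance at least three. Glue
the caps to $W'$ by maps chosen by Proposition~\ref{pro:barrier}. The resulting
closed manifold is $M = M_k$.

\begin{lem}
\label{lem:hyperbolic}
$M$ is a hyperbolic Haken manifold.
\end{lem}

\begin{proof}
$M$ is the union of the $N_s'$, the $Y_\ell$ and the caps. These are
irreducible and have incompressible boundary, so $M$ is Haken. Every gluing
surface has a $Y_\ell$ or a cap on one side, and these pieces contain no
essential annuli. So an incompressible torus can be isotoped into one piece,
which is impossible by Lemma~\ref{lem:atoroidal} and
Proposition~\ref{pro:distance}(1). Moreover $M$ is not Seifert fibered, since
an incompressible surface of genus at least two in a closed Seifert manifold
cuts it into $I$-bundles. The lemma follows from Thurston's hyperbolization
theorem \cite{thurston}.
\end{proof}

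\section{Decomposing $N$.}
\label{sec:decomposing}

We call a closed surface in the interior of $N$ \emph{normal} if it meets
$P^\circ \times S^1$ in $(\text{arcs and circles}) \times S^1$, meets each page
in surfaces $Q \times \{\text{point}\}$, and meets each $X_t$ in fibers. The
next proof adapts an argument of Bachman and Schleimer \cite{bs}.

\begin{pro}
\label{pro:normal}
Let $\s$ be a closed, possibly disconnected, incompressible surface in $N$
without sphere components. If $-\chi(\s) \leq 2G^2$, then $\s$ is isotopic to a
normal surface.
\end{pro}

\begin{proof}
Isotope $\s$ to meet the annuli $(\text{door}) \times S^1$ and the tori $T_t$
minimally. Then $\s \cap (P^\circ \times S^1)$ is incompressible. It misses the
walls, so no component is horizontal, and we may take it to be vertical
\cite[VI.34]{jaco}. In particular the curves of $\s \cap T_t$ are parallel to
$\partial F$. The surface $\s \cap X_t$ is incompressible and has no annulus
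component.

\medskip
\noindent{Claim.} Some fiber of $X_t$ meets $\s$ transversely, and only in
curves that are trivial or peripheral in that fiber.

\begin{proof}[Proof of Claim]
Arrange that each component of $\s \cap T_t$ lies in a fiber, and that the
bundle projection is Morse on the interior of $\s \cap X_t$. We may assume that
the resulting exceptional fibers are all distinct. Suppose that the claim
fails. Between each two consecutive exceptional fibers choose a curve of $\s$
that is essential and non-peripheral in a fiber. Curves on the two sides of an
exceptional fiber are disjoint up to isotopy in $F$. Hence the lifts of the
chosen curves to $F \times \mathbb{R}$ span a connected, $\varphi$-invariant
subgraph of the curve complex of $F$.

The chosen curves are disjoint, essential and non-peripheral in
$\s \cap X_t$. They lie on components of negative Euler characteristic, since a
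torus component is parallel to $T_t$. So they fall into at most
$\frac32|\chi(\s)| \leq 3G^2$ isotopy classes in $\s \cap X_t$. Curves in one
class are homotopic in $X_t$, and therefore define the same $\varphi$-orbit in
the curve complex. Our subgraph is thus infinite and connected, with at most
$3G^2$ orbits of vertices. It contains an embedded path of length $3G^2$, and
two vertices of this path lie in the same orbit. This gives a curve $c$ and
$p \neq 0$ so that $c$ and $\varphi^p(c)$ are at distance at most $3G^2$,
contradicting Lemma~\ref{lem:bundle}(2).
\end{proof}

Choose such a fiber in every $X_t$. Remove the trivial curves of intersection
by innermost disk isotopies. Then push the peripheral curves across $T_t$ into
$P^\circ \times S^1$. Now $\s$ misses the chosen fibers. These cut each $X_t$
into a product $F \times I$, attached to $P^\circ \times S^1$ along
$\partial F \times I$ in the same way as a page. Keeping $\s$ off the chosen
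fibers, minimize its intersection with all the attaching annuli. In each
product, the components of $\s$ are incompressible and not parallel into these
annuli, so they are horizontal \cite[Proposition~3.1]{waldhausen}. In
$P^\circ \times S^1$ they are vertical, as before.
\end{proof}

For the rest of this section we fix a generalized Heegaard splitting of $N$
whose interior thin levels are normal.

\begin{dfns}
\label{dfn:slabs}
\begin{enumerate}
\item We call $X_t$, and also the hole $D_t$, \emph{uncut} if $X_t$ meets no
  thin level.
\item The thin levels cut the pages and the remaining $X_t$ into products
  $Q \times J$, called \emph{slabs}. (In $X_t$ we have $Q = F$.) A slab in the
  block $R$ is a \emph{minimum} if both of its faces lie in $\dout R$, a
  \emph{maximum} if both lie in $\din R$, and \emph{monotone} otherwise.
\item The thin levels cut $P^\circ$ into connected surfaces $\Delta$, called
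  \emph{regions}. We say that $\Delta$ belongs to the block $R$ that contains
  $\Delta \times S^1$. We write $\din\Delta$ for the part of $\partial \Delta$
  over which lies $\din R$. Each component of $\din \Delta$ is a wall, or an
  arc or circle coming from a thin level.
\item A slab is attached to regions along annuli $J \times S^1$, where $J$ is
  an interval in a door or in the boundary of a hole. We write $\mu(\Delta)$
  for the number of these intervals in $\partial\Delta$ that belong to maxima.
\end{enumerate}
\end{dfns}

Along a page, or around an $X_t$, the minima and maxima alternate. If $X_t$ is
cut, then it contains equally many of each. It contains at least one of each,
as otherwise its slabs would yield a directed cycle of blocks.

In the next proposition $b_i$ denotes the dimension of homology over $\ff$.

\begin{pro}
\label{pro:handles}
Let $e$ be the number of uncut $X_t$, and let $\mathcal{D}$ be any set of
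regions that are not adjacent to an uncut hole. Then:
$$h(N) \ \geq\ 4ke \ + \sum_{\text{\rm minima } Q \times J} |\chi(Q)|
\ + \sum_{\Delta \in \mathcal{D}}
\big( b_1(\Delta,\din\Delta) - \mu(\Delta) \big).$$
\end{pro}

\begin{proof}
It suffices to prove the corresponding inequality for one block $R$. We define
a local system $V$ on $R$, with fiber $\ff^2$, one piece at a time.
\begin{itemize}
\item On an uncut $X_t$ the holonomy is the scalar $\rho$ of
  Lemma~\ref{lem:bundle}.
\item On $\Delta \times S^1$ with $\Delta \in \mathcal{D}$ it is trivial.
\item On $\Delta \times S^1$ with $\Delta \notin \mathcal{D}$ it is scalar,
  equals $-1$ on the $S^1$ factor, and agrees with $\rho$ on the tori around
  uncut holes. This is possible because $\Delta$ is planar and has a boundary
  component that does not bound an uncut hole.
\item On a slab $Q \times J$ the holonomy around each component of
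  $\partial Q$ has now been prescribed to be $I$ or $-I$. It extends over $Q$,
  because $Q$ has positive genus and $-I$ is a commutator in
  $\mathrm{SL}_2(\ff)$.
\end{itemize}
For a subspace $Z \subset R$ put
$$\delta(Z) = \tfrac12 \big( b_1(Z, Z \cap \din R; V) -
 b_0(Z, Z \cap \din R; V) \big).$$
The handle decomposition given by $S_R$ shows that $h(R) \geq \delta(R)$. Write
$R = A \cup B$, where $A$ is the union of the pieces $\Delta \times S^1$, and
$B$ is the union of the slabs and the uncut $X_t$. The Mayer--Vietoris sequence
gives:
\begin{equation}
\label{eq:mv}
\delta(R) \geq \delta(A) + \delta(B) - \delta(A \cap B).
\end{equation}
We evaluate each term. Note that a product with $S^1$ is acyclic if the
holonomy is scalar and equals $-1$ around $S^1$.

For $\Delta \in \mathcal{D}$ the K\"unneth formula gives
$\delta(\Delta \times S^1) = b_1(\Delta,\din\Delta)$. For the other regions
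$\delta(\Delta \times S^1)=0$.

An uncut $X_t$ has $\delta = 4k$, by Lemma~\ref{lem:bundle}(3). A monotone slab
has $\delta = 0$. A minimum misses $\din R$, and $H_2(Q;V)=0$, so it has
$\delta = |\chi(Q)|$. For a maximum the relative homology is $H_{*-1}(Q;V)$, so
$\delta \geq 0$.

The components of $A \cap B$ are tori $T_t$ and annuli $J \times S^1$. The tori
are acyclic. An annulus on a monotone slab or on a minimum has $\delta = 0$. An
annulus on a maximum has $\delta = 1$ if the adjacent region is in
$\mathcal{D}$, and $\delta = 0$ otherwise.

Substituting these values into Inequality~(\ref{eq:mv}) proves the proposition.
\end{proof}

\section{Estimating $g(W)$.}
\label{sec:lower}

\begin{pro}
\label{pro:lower}
$g(W) \geq 5k^3 - 8k^2$.
\end{pro}

\begin{proof}
We may assume that $g(W) \leq G$. Take a strongly irreducible generalized
Heegaard splitting of $W$ of genus at most $g(W)$. By the choice of the gluing
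maps, each component of each $\partial Y_\ell$ is isotopic to a thin level. By
Proposition~\ref{pro:distance}(1), all the thin levels in $Y_\ell$ are boundary
parallel. So after an isotopy each $Y_\ell$ is a block, and each $N_s$ is a
union of blocks. By Proposition~\ref{pro:distance}(2), the top and the bottom
of $Y_\ell$ are $\din Y_\ell$ and $\dout Y_\ell$, in some order.

Every block has $h, h^* \geq 1$. By Equation~(\ref{eq:genus}) there are at most
$G$ blocks, and each satisfies $-\chi(\din R) \leq -\chi(S_R) \leq 2G$. So the
interior thin levels have total Euler characteristic at least $-2G^2$. By
Proposition~\ref{pro:normal} we may assume that those inside each $N_s$ are
normal. We will show that for each $N = N_s$:
\begin{equation}
\label{eq:local}
h(N) + h^*(N) \geq 2(5k^2 - 8k).
\end{equation}
Summing over the $k$ values of $s$ and using Equation~(\ref{eq:genus}) then
proves the proposition. There are two cases.

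\medskip
\noindent{\bf Case 1.} Some large page of $N$ contains a minimum or a maximum.
\medskip

Reversing the transverse orientations if necessary, we may assume that it
contains a minimum. Proposition~\ref{pro:handles} with
$\mathcal{D} = \emptyset$ gives $h(N) \geq |\chi(Q)| \geq 10k^2$. Since
$h^*(N) \geq 0$, Inequality~(\ref{eq:local}) holds.

\medskip
\noindent{\bf Case 2.} All the slabs in the large pages of $N$ are monotone.
\medskip

This hypothesis is unchanged when the orientations are reversed, so it suffices
to prove that $h(N) \geq 5k^2-8k$.

Each large page is now directed from one face to the other. Each $Y_\ell$ that
joins two consecutive levels of $N$ is directed from bottom to top or from top
to bottom. These directions agree along the gluing surfaces. So, for $i<i'$,
there is a directed path of blocks between any slab in a large page of level
$i$ and any slab in a large page of level $i'$. As there are no directed
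cycles, we conclude:
\begin{equation}
\label{eq:levels}
\text{no block contains slabs of large pages of two different levels.}
\end{equation}

By a \emph{unit} we mean an uncut $X_t$, or a maximum contained in some $X_t$.
Each $X_t$ contains at least one unit, so the number of units is $k-1+x$ for
some $x \geq 0$. The \emph{regions of a unit} are those to which it is
attached. They lie in the same block as the unit. We say that a unit
\emph{serves} a socket if one of its regions meets a door of that socket. By
(\ref{eq:levels}), all the sockets served by one unit have the same level. In
particular there are at most two of them.

\medskip
\noindent{Claim.} At least $k - 3x$ sockets are served by no unit.

\begin{proof}[Proof of Claim]
Call a unit \emph{solitary} if it is the only unit in its $X_t$. Let $n$ be the
number of solitary units; then $n \geq k-1-x$.

Suppose that a solitary unit in $X_t$ serves both $q_{1,i}$ and $q_{2,i}$. Then
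these sockets are joined by an arc in the disk $P$ that runs only through the
regions of the unit and the hole $D_t$. Suppose that another solitary unit
serves both $q_{1,i'}$ and $q_{2,i'}$, where $i' \neq i$. It lies in a
different $X_t$, and by (\ref{eq:levels}) it lies in a different block. So the
two arcs can be chosen disjoint. But by (\ref{eq:order}) their endpoints are
linked in $\partial P$, which is impossible.

Hence the solitary units serve at most $n+1$ sockets in all. Each of the other
units serves at most two. So the number of served sockets is at most
$$n + 1 + 2(k-1+x-n) \ =\ 2k - 1 + 2x - n \ \leq\ k + 3x.$$
There are $2k$ sockets, and the claim follows.
\end{proof}

Let $u$ be the number of sockets that are not served, and let $\mathcal{D}$ be
the set of regions that are not regions of any unit. We show that
\begin{equation}
\label{eq:saddles}
\sum_{\Delta \in \mathcal{D}} b_1(\Delta,\din\Delta) \geq (k-1)u.
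\end{equation}
In each socket, either the low walls or the high walls lie in $\din N$. Mark
these walls in each of the $u$ unserved sockets, so that at least $ku$ walls
are marked. Start with the union of the marked walls, and add the regions of
$\mathcal{D}$ one at a time, in an order compatible with the order of the
blocks. When $\Delta$ is added, it meets the previous union in some of the
components of $\din\Delta$. So the number of components of the union that
contain a marked wall drops by at most
$\max\{|\din\Delta| - 1, 0\} \leq b_1(\Delta,\din\Delta)$. At the end the union
contains every unserved socket entirely, because each point of a socket lies in
a region that meets one of its doors. So at most $u$ such components remain.
This proves Inequality~(\ref{eq:saddles}).

We now apply Proposition~\ref{pro:handles}. Each cut $X_t$ has as many minima
as maxima, and $|\chi(F)| = 4k$. So the uncut $X_t$ and the minima in the cut
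$X_t$ together contribute $4k(k-1+x)$. The only maxima attached to regions of
$\mathcal{D}$ lie in small pages. In a small page each minimum contributes $1$,
each maximum is attached along a single annulus, and the number of maxima
exceeds the number of minima by at most one. So each of the $2k+2$ small pages
contributes at least $-1$. Using the Claim and Inequality~(\ref{eq:saddles}) we
get:
\begin{eqnarray*}
h(N) &\geq& 4k(k-1+x) + (k-1)(k-3x) - (2k+2) \\
&\geq& 5k(k-1) - 2k - 2 \\
&\geq& 5k^2 - 8k.
\end{eqnarray*}
This establishes Inequality~(\ref{eq:local}) in both cases.
\end{proof}

\section{Estimating $g(\wt M)$.}
\label{sec:upper}

We first construct the double cover. Let $\wt X$ be the mapping torus of
$\varphi^2$, regarded as a double cover of $X$, with bundle projection
$\theta : \wt X \to \mathbb{R}/2\mathbb{Z}$. Since $\varphi$ permutes the $4k$
components of $\partial F$ cyclically, $\partial \wt X$ consists of two tori.
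Each maps homeomorphically to $T$ and meets each fiber in $2k$ circles.

To form a double cover $\wt N$ of $N$, take two copies of the union of
$P^\circ \times S^1$ and the pages. We call these the \emph{sheets} $\sigma=0$
and $\sigma=1$. For each $t$, attach one copy $\wt X_t$ of $\wt X$, with one
boundary torus on each sheet. Every component of $\partial N$ has two
homeomorphic lifts, one in each sheet.

To form $\wt W$, take $\wt N_1,\dots,\wt N_k$ and two copies $Y_\ell^0$ and
$Y_\ell^1$ of each $Y_\ell$. For the socket $q_{j,i}$ in the sheet $\sigma$,
define $\varepsilon \in \{0,1\}$ by
\begin{equation}
\label{eq:parity}
\varepsilon \equiv \sigma + i + j \pmod 2.
\end{equation}
Glue its low surface to $Y_{\ell-1}^\varepsilon$ and its high surface to
$Y_\ell^\varepsilon$, by the same maps as in $W$. Changing $\sigma$ changes
$\varepsilon$, so $\wt W$ is a double cover of $W$. It is connected because
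$\wt X$ is.

The arc $\alpha_t$ lies in a fiber and has both ends on one boundary circle. So
each lift of $\widehat\alpha_t$ has both ends in the same sheet, and every
component of $\partial W'$ has two homeomorphic lifts to the preimage $\wt W'$
of $W'$. Attaching two copies of each cap gives a connected double cover
$\wt M \to M$.

We will use the following elementary fact.

\begin{lem}
\label{lem:extension}
Let $v$ be a smooth function without critical points, defined near the boundary
of a disk. Suppose that its restriction to the boundary has $p \geq 1$ local
extrema, where an extremum may be an interval on which $v$ is constant. Then
$v$ extends to a Morse function on the disk with $O(p)$ critical points.
\end{lem}

\begin{proof}
In polar coordinates $(r,\vartheta)$ consider $v(1,\vartheta) + \Lambda(1-r)$,
with $\Lambda$ large. It has no critical point away from the center, where it
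can be smoothed to have a single maximum. Interpolate between this function and
$v$ in a thin collar. A critical point is needed only at a boundary extremum
where the two normal derivatives have opposite signs, and one at each such
extremum is enough.
\end{proof}

\begin{pro}
\label{pro:upper}
$g(\wt M) \leq 4k^3 + O(k^2)$.
\end{pro}

\begin{proof}
We construct a Morse function $f$ on $\wt W$ that is constant on each gluing
surface and each boundary component, and count its critical points of index
one.

\medskip
\noindent{\bf The pieces $Y_\ell^\varepsilon$.} Use the given Heegaard
splitting, with $f$ increasing from $\ell+\varepsilon-\frac1{10}$ on the bottom
to $\ell+\varepsilon+\frac1{10}$ on the top. Thus the two copies of the chain
are shifted by one step relative to each other. For $0<\ell<k^2$, the genus of
the Heegaard surface exceeds the total genus of the bottom, and that of the
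top, by $O(1)$. So there are $O(1)$ critical points in each such piece. The
four end pieces have $O(k^2)$ each. The total is $O(k^2)$.

\medskip

We set $f=-1$ on $\partial\wt W$, with $f$ increasing into $\wt W$. It remains
to define $f$ on each $\wt N = \wt N_s$. To simplify the notation we subtract
$(s-1)k$ from all values. Define the \emph{altitude} of the socket $q_{j,i}$ in
the sheet $\sigma$ to be $t = i + \varepsilon$. Then $f = t - \frac9{10}$ on
its low surface and $f = t - \frac1{10}$ on its high surface. The function must
increase as we enter $\wt N$ from a low surface, and decrease as we enter from
a high surface.

\medskip
\noindent{\bf The pages and the bundles.} On a large page let $f$ be an
increasing function of the $I$ coordinate. It has no critical points.

On a small page let $f$ be a function of the $I$ coordinate with a single
interior maximum. On $\wt X_t$ let
$$f = t - \tfrac12 + \tfrac1{10}\sin(\pi\theta),$$
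where the lifts of $\alpha_t$ lie in the fibers $\theta = 0$ and $\theta = 1$.
These functions have whole critical surfaces, which we perturb as follows. On a
critical surface $Q$ choose a Morse function that vanishes on $\partial Q$,
increases into $Q$, and has one maximum, $1-\chi(Q)$ saddles and no other
critical points. Add a small multiple of it near a critical surface of minima,
and subtract a small multiple near a critical surface of maxima, using a cutoff
in the transverse direction. This leaves $O(1)$ critical points in each small
page. In $\wt X_t$ it leaves $4k+1$ points of index one near the lowest fiber,
and one near the highest fiber.

On the boundary of each sheet's copy of $P^\circ \times S^1$, the function is
now independent of the $S^1$ coordinate. Around $\partial D_t$ it has $2k$
minima and $2k$ maxima, with values in $[t-\frac35,\, t-\frac25]$. It must
decrease as we enter $P^\circ$ from one of these minima, and increase as we
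enter from one of these maxima.

\medskip
\noindent{Claim.} In each sheet the boundary data extend to a Morse function
$v$ on $P^\circ$ that has $O(k)$ critical points and increases along every
tether, from $\partial P$ to the hole.

\begin{proof}[Proof of Claim]
Define $v$ near the tethers so that it increases along them. Cutting $P^\circ$
along the tethers gives a disk. On its boundary the circles $\partial D_t$
appear as intervals, those with $t$ odd in place of $\omega_1$ and those with
$t$ even in place of $\omega_2$, in decreasing order of $t$.

By Equation~(\ref{eq:parity}), every socket of row $j$ has altitude congruent
to $\sigma + j$ modulo two. For $2 \leq t \leq k$, the sockets of altitude $t$
are therefore $q_{j,t-1}$ and $q_{j,t}$, where $j \equiv \sigma + t$. The only
remaining sockets are one of altitude $1$ and one of altitude $k+1$.

We join each $\partial D_t$ by two bands to the two sockets of altitude $t$.
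All the bands can be chosen disjoint. Indeed, if $\sigma = 0$, then the bands
from row $1$ go to the holes tethered to $\omega_1$, and those from row $2$ go
to the holes tethered to $\omega_2$. If $\sigma=1$, then row $1$ goes to
$\omega_2$ and row $2$ goes to $\omega_1$. By (\ref{eq:order}), in either case
each row is adjacent to the wall that it uses, and the two rows with their
walls occupy disjoint intervals of the boundary. The altitudes increase along a
row and the holes decrease along a wall, so the bands in each interval are
nested.

We make the bands wide. One end of a band contains all the walls of the socket
except the first and the last. These are $2k-1$ alternating extrema, beginning
and ending with a maximum. The other end contains a string of $2k-1$ extrema on
$\partial D_t$, also beginning and ending with a maximum. There is room for two
disjoint strings of this kind among the $4k$ extrema.

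Parametrize a band as $[0,1]^2$ so that the boundary values $\beta_0(a)$ on the
socket and $\beta_1(a)$ on the hole rise and fall together. On the band put
$$v(a,b) = (1-b)\,\beta_0(a) + b\,\beta_1(a).$$
Then $\partial v/\partial a$ vanishes only on the walls and where $\beta_1$ has
an extremum. At those places $\partial v/\partial b = \beta_1(a)-\beta_0(a)$ is
nonzero, since
$$t - \tfrac9{10} \ <\ t-\tfrac35 \ \leq\ \beta_1 \ \leq\ t - \tfrac25
\ <\ t-\tfrac1{10}.$$
More precisely, $v$ increases from each low wall to the opposite minimum, and
decreases from each high wall to the opposite maximum. These are the required
directions at both ends. So $v$ has no critical point in the bands, and fits
with the boundary data.

The complement of the bands consists of $O(k)$ disks. The total number of
extrema on their boundaries is $O(k)$: there are $O(1)$ for each band, tether
and gap, and $O(k)$ for each of the two sockets without a band. The claim now
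follows from Lemma~\ref{lem:extension}.
\end{proof}

On each copy of $P^\circ \times S^1$ let $f = v$, perturbed so that each
critical circle becomes two critical points. The number of index one critical
points in $\wt N_s$ is then at most
$$(k-1)(4k+2) + O(k) = 4k^2 + O(k).$$
Summing over $s$ and adding the pieces $Y_\ell^\varepsilon$, we obtain a handle
decomposition of $\wt W$, built on $\partial \wt W$, with $4k^3 + O(k^2)$
1-handles.

Consider a lift of an arc $\widehat\alpha_t$. Starting from either end on
$\partial\wt W$, the function $f$ increases along the tether, and it is
constant on the part in $\wt X_t$. After a small isotopy, $f$ has a single
maximum and no other critical point on the arc. Drilling out such an arc, and
counting the new tube as part of the boundary on which we build, adds one
2-handle and no other handle. So $\wt W'$ is built on $\partial\wt W'$ with the
same number of 1-handles. Finally, each of the $4k$ caps is built from the
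empty set with $O(k)$ 1-handles. Placing the caps first gives a handle
decomposition of $\wt M$ with at most $4k^3+O(k^2)$ 1-handles, and this number
bounds the Heegaard genus.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}.}
\label{sec:proof}

Fix $k \geq 5$. Let $M_k = M$ be the manifold constructed in
Section~\ref{sec:construction}, and let $\wt M_k = \wt M$ be its connected
double cover from Section~\ref{sec:upper}. By Lemma~\ref{lem:hyperbolic}, $M$
is a closed orientable hyperbolic manifold. Conclusion~(2) is
Proposition~\ref{pro:upper}.

To prove Conclusion~(1) we may assume that $g(M) \leq G$. Take a strongly
irreducible generalized Heegaard splitting of $M$ of genus at most $g(M)$. The
caps were attached as in Proposition~\ref{pro:barrier}, so after an isotopy the
components of $\partial W'$ are thin levels. Amalgamating the blocks inside
$W'$ gives a Heegaard surface for $W'$. Amalgamating it further with the blocks
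in the caps cannot lower its genus, and hence $g(W') \leq g(M)$.

The manifold $W$ is obtained from $W'$ by attaching 2-handles along
$\partial W'$, one for each drilled arc, and this creates no boundary spheres.
So every Heegaard surface for $W'$ is a Heegaard surface for $W$. By
Proposition~\ref{pro:lower}:
$$g(M) \ \geq\ g(W') \ \geq\ g(W) \ \geq\ 5k^3 - 8k^2.$$
This proves Conclusion~(1), and with it Theorem~\ref{thm:main}. \qed

\end{document}
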